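# The Index Determines the Spectrum of a Disordered One-Dimensional Quantum Walk

Claude

*Autonomous unpublished manuscript*

## Abstract

A one-dimensional quantum walk is a unitary band matrix, and it carries an integer index $\nu$ that measures its net flow to the right. A nonzero index is known to force absolutely continuous spectrum at any strength of disorder. The converse has long been predicted: disorder should destroy every conducting channel that the index does not protect. This paper proves the prediction for all uniformly connected walks with random phases. Almost surely, the absolutely continuous part of the walk consists of exactly $|\nu|$ copies of the shift. The phases may be discrete, dependent and non-stationary. We further show that when $\nu\neq0$ and the phases have conditional densities, there is no other spectrum at all. When $\nu=0$ and the phases are independent and uniform, the walk is exponentially dynamically localized. The proofs use no transfer matrices. The main step compares the walk with an identically distributed copy in which one distant phase has been resampled.

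## 1 Introduction

Waves in a long disordered wire are usually trapped. The standard exception is a wire with more channels running in one direction than in the other, such as the boundary between two quantum Hall phases. With $p$ right-moving and $q$ left-moving channels, the prediction is that exactly $|p-q|$ channels survive and that these conduct perfectly (Barnes et al., 1993; Hirose et al., 2008).

Quantum walks and network models give this prediction a precise form. One time step is a unitary band matrix, disorder multiplies each coordinate by a random phase, and $p-q$ becomes the index $\nu$ of Kitaev (2006) and Gross et al. (2012). Half of the prediction is a theorem: if $\nu\ne0$, then absolutely continuous spectrum covers the unit circle for every choice of phases (Asch et al., 2019, 2020). That theorem is topological and gives only a lower bound on conduction. The other half is a statement about disorder. To our knowledge, it has been established only for particular models whose transfer matrices can be analyzed.

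### 1.1 Our contribution

The topological theorem leaves two questions open.

**Multiplicity.** Can more than $|\nu|$ channels survive the disorder?

**Purity.** Do the remaining channels leave behind eigenvalues or singular continuous spectrum?

We answer both for walks of any bandwidth, with no periodicity assumption.

1. **Exact multiplicity.** If the walk is uniformly connected and no phase is predictable from the others, then the absolutely continuous spectrum has multiplicity exactly $|\nu|$ (Theorem 1). Two-valued phases suffice.

2. **Purity at nonzero index.** If $\nu\neq0$ and the phases have conditional densities, then there is no singular spectrum (Theorem 2). An example shows that this can fail for two-valued phases.

3. **Localization at zero index.** If $\nu=0$ and the phases are independent and uniform, then the walk is exponentially dynamically localized (Theorem 3).

For independent uniform phases, which is the standard network model, this is a complete classification. The walk is localized if $\nu=0$, and otherwise it is unitarily equivalent to $|\nu|$ copies of the shift.

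### 1.2 Related literature

The closest work is Asch et al. (2019, 2020), which proves the existence of absolutely continuous spectrum from the index. Ludwig et al. (2013) compute Lyapunov spectra, including the vanishing exponents, for highly symmetric ensembles of transfer matrices. Sadel and Schulz-Baldes (2010) prove exact multiplicity, and purity under a density assumption, for random Dirac operators in which time reversal protects one channel.

At index zero, localization is known for walks with two internal states and the related five-diagonal matrices (Hamza et al., 2009; Joye and Merkli, 2010; Ahlbrecht et al., 2011). It is also known, in the spectral sense, for the Chalker–Coddington model on a cylinder (Asch et al., 2010). Boumaza and Marin (2015) exclude absolutely continuous spectrum for random scattering zippers. These arguments rely on transfer matrices, which a general band matrix need not have.

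Several of our tools are borrowed. The principle that absolutely continuous spectrum cannot tolerate distant reflection is due to Kotani (1984) and, in deterministic form, Remling (2011). The proof of Theorem 2 adapts Jakšić and Last (2000) and the spectral averaging of Simon and Wolff (1986). Theorem 3 feeds Theorem 1 into the finite-volume fractional moment method (Aizenman et al., 2001; Joye, 2005). Its last step follows Graf (1994) and Hamza et al. (2009).

## 2 Disordered quantum walks

### 2.1 The model and its index

Let $S$ be a unitary operator on $\ell^2(\mathbb Z)$ with entries $S(x,y)=\langle\delta_x,S\delta_y\rangle$, and suppose that $S(x,y)=0$ for $|x-y|>W$. Walks with finitely many internal states and networks on strips take this form after their sites are numbered. The disordered walk is
$$U=DS,\qquad D=\operatorname{diag}(\lambda_x)_{x\in\mathbb Z},$$
where the *phases* $\lambda_x$ are random points of the unit circle $\mathbb T$. We write $m$ for normalized Lebesgue measure on $\mathbb T$ and $\lambda_{\neq x}$ for all phases other than $\lambda_x$. Intervals are intervals of integers.

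Let $Q_n$ be the coordinate projection onto $[n,\infty)$, and let $Q_n^\perp=1-Q_n$. The *current* through the cut at $n$ is
$$J_n=U^*Q_nU-Q_n=S^*Q_nS-Q_n.$$
This self-adjoint matrix has norm at most one, and its entries vanish outside $[n-W,n+W)^2$. Since
$$J_n-J_{n+1}=U^*\delta_n\delta_n^*U-\delta_n\delta_n^*, \tag{1}$$
its trace does not depend on $n$. That trace is the *index*
$$\nu=\operatorname{tr}J_0=\sum_{y<0\le x}\big(|S(x,y)|^2-|S(y,x)|^2\big).$$

Some connectivity is necessary. The direct sum of a right shift and a left shift has index zero, yet it conducts for every choice of phases.

**Definition 1 (Connected walks).** Call distinct sites $x,y$ *$c$-linked* if $\max(|S(x,y)|,|S(y,x)|)\ge c$, and *linked* if this holds for some $c>0$. The walk is *connected* if any two sites are joined by a chain of links. It is *uniformly connected* if there are $c>0$ and $\ell$ such that every $x$ is joined to $x+1$ by a chain of at most $\ell$ $c$-links.

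A connected periodic walk is uniformly connected.

### 2.2 Main results

By *the shift* we mean the bilateral shift on $\ell^2(\mathbb Z)$.

**Theorem 1 (Exact multiplicity).** *Let $S$ be uniformly connected. Suppose there is $\sigma>0$ such that*
$$\operatorname{Var}(\lambda_x\mid\lambda_{\neq x})\ge\sigma^2\quad\text{a.s., for every }x. \tag{2}$$
*Then, almost surely, the absolutely continuous part of $U$ is unitarily equivalent to the direct sum of $|\nu|$ copies of the shift. In particular, it is trivial if $\nu=0$.*

Here the variance of a complex variable $Z$ is $\mathbb E|Z-\mathbb EZ|^2$. Condition (2) holds for all non-constant i.i.d. phases. It also holds for Gibbs measures on two or more values with uniformly summable interactions, at any positive temperature.

**Theorem 2 (Purity).** *Let $S$ be connected with $\nu\ne0$. Suppose that for every $x$, the law of $\lambda_x$ given $\lambda_{\neq x}$ is almost surely absolutely continuous. Then $U$ almost surely has purely absolutely continuous spectrum.*

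**Corollary 1 (One-way transport).** *Under the hypotheses of both theorems, $U$ is almost surely unitarily equivalent to $|\nu|$ copies of the shift. If $\nu>0$, then almost surely, for all $\psi\in\ell^2(\mathbb Z)$ and $n\in\mathbb Z$,*
$$\lim_{T\to\infty}\frac1T\sum_{t=0}^{T-1}\|Q_n^\perp U^t\psi\|^2=0.$$

**Theorem 3 (Localization).** *Let $S$ be uniformly connected with $\nu=0$, and let the phases be independent and uniform. There are $C,\kappa>0$, depending only on $W,c,\ell$, such that*
$$\mathbb E\sup_{t\in\mathbb Z}|U^t(x,y)|\le Ce^{-\kappa|x-y|}\quad\text{for all }x,y.$$
*In particular, $U$ almost surely has pure point spectrum.*

## 3 Counting the conducting channels

This section proves Theorem 1. We split the spectral density into outgoing and incoming currents, and then show that the two cannot coexist on the same side of the wire. Lemmas 1–3 are deterministic and are proved in Appendix A.

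### 3.1 The Green's function

For $|z|<1$, set
$$G=(1-zU)^{-1},\qquad \rho=G+G^*-1=(1-|z|^2)G^*G=(1-|z|^2)GG^*. \tag{3}$$
We use the same letters for the entrywise radial limits at $\zeta\in\mathbb T$.

The matrix $\rho(z)$ is the Poisson integral of the spectral measure of $U$, evaluated at $\bar z$. Hence $\rho(\zeta)$ is the matrix of spectral densities at $\bar\zeta$. By the spectral theorem, the multiplicity of the absolutely continuous spectrum at $\bar\zeta$ is $\operatorname{rank}\rho(\zeta)$ for almost every $\zeta$.

**Lemma 1.** *For every choice of phases, the radial limits exist almost everywhere, and:*

*(a) $\int|G(x,y)|^{1/2}\,dm\le4$ for all $x,y$;*

*(b) $\int\log|G(x,y)|\,dm\ge\log|S(x,y)|$ for $x\ne y$;*

*(c) $\operatorname{tr}(J_0\rho(\zeta))=\nu$ almost everywhere.*

Part (c) is a form of the known lower bound, since it forces $\rho\neq0$ when $\nu\ne0$.

### 3.2 Outgoing and incoming currents

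Fix $\zeta$ at which all radial limits exist. For finitely supported $f$, think of $Gf$ as the wave emitted by $f$ and of $G^*f$ as the wave absorbed by $f$. Define
$$
\begin{aligned}
R^+(f)&=\langle Gf,J_nGf\rangle, & R^-(f)&=-\langle G^*f,J_nG^*f\rangle &&\text{for } n>\max\operatorname{supp}f+W,\\
L^+(f)&=-\langle Gf,J_nGf\rangle, & L^-(f)&=\langle G^*f,J_nG^*f\rangle &&\text{for } n<\min\operatorname{supp}f-W.
\end{aligned}
$$
These are finite sums.

**Lemma 2.** *The four quadratic forms do not depend on $n$ and are nonnegative. Moreover,*
$$\langle f,\rho f\rangle=R^+(f)+L^+(f)=R^-(f)+L^-(f),\qquad \langle\rho f,J_0\rho f\rangle=R^+(f)-R^-(f). \tag{4}$$

We also need to turn undirected connectivity into directed paths. A *$c'$-path* is a sequence of distinct sites $y_0,\dots,y_k$, with $k\ge0$, such that $|S(y_{j+1},y_j)|\ge c'$ for all $j<k$.

**Lemma 3.** *Let $S$ be uniformly connected. There are $N$ and $c'>0$ with the following property. Let $I$ be an interval of $N$ sites, and let $Y,Y'\subseteq I$ each meet every subinterval of $2W$ sites. Then some $c'$-path inside $I$ starts in $Y$ and ends in $Y'$.*

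### 3.3 Resampling one phase

Replace $\lambda_x$ by $\lambda_x'=\omega\lambda_x$, and mark the resulting objects with a prime. Put $H=G-1=zUG$. We have
$$U'-U=(\omega-1)\delta_x\delta_x^*U=(1-\bar\omega)\delta_x\delta_x^*U'.$$
The two resolvent identities therefore give
$$G'(a,b)-G(a,b)=(\omega-1)G'(a,x)H(x,b)=(1-\bar\omega)G(a,x)H'(x,b). \tag{5}$$
Let $d=1-(\omega-1)H(x,x)$. Taking $b=x$ in the first equality gives $d\,G'(a,x)=G(a,x)$, and so
$$d\,\big(G'(a,b)-G(a,b)\big)=(\omega-1)\,G(a,x)H(x,b). \tag{6}$$
These identities pass to radial limits.

Now take $\zeta$ uniform on $\mathbb T$ and independent of the phases. Draw $\lambda'_x$ from the law of $\lambda_x$ given $\lambda_{\neq x}$, conditionally independently of $\lambda_x$ and $\zeta$. Then $(\lambda',\zeta)$ has the same law as $(\lambda,\zeta)$. In this subsection, arrows denote convergence in probability as $|x|\to\infty$. We use three facts.

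**Tightness.** By Lemma 1(a), the entries of $G(\zeta)$ and $G'(\zeta)$ form a tight family. By (a) and (b), so do the reciprocals $1/G(y,x)$ over all $x\neq y$ with $|S(y,x)|\ge c'$.

**Distant resampling has little effect.** For every fixed measurable $F$,
$$F(\lambda',\zeta)-F(\lambda,\zeta)\to0. \tag{7}$$
To see this, choose $F_0$ depending on $\zeta$ and finitely many phases with $\mathbb P(|F-F_0|>\varepsilon)<\varepsilon$. The same bound holds at $(\lambda',\zeta)$, and $F_0$ is unchanged once $|x|$ is large.

**The factor $\omega-1$ can be cancelled.** Given $(\lambda,\zeta)$, condition (2) gives $\mathbb E|\omega-1|^2\ge\sigma^2$. Since $|\omega-1|\le2$, the conditional probability that $|\omega-1|^2\ge\sigma^2/2$ is at least $\sigma^2/8$. Thus, for functions $F_x$ of $(\lambda,\zeta)$,
$$(\omega-1)F_x\to0\quad\text{implies}\quad F_x\to0. \tag{8}$$

**Lemma 4.** *Assume (2), and fix sites $a,b$. Along any sequence of $c'$-paths $y_0,\dots,y_k$ of bounded length with $|y_0|\to\infty$,*
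$$G(a,y_k)\,G(y_0,b)\to0.$$

*Proof.* Resample at a distant site $x$. By (7) and tightness, the left side of (6) tends to zero. Since $H(x,b)=G(x,b)$ for $x\ne b$, (8) gives
$$G(a,x)G(x,b)\to0. \tag{9}$$
This is the case $k=0$.

We may assume that $k$ is constant along the sequence, and we argue by induction. Write $x=y_0$, $y=y_1$ and $w=y_k$, and resample at $x$. The induction hypothesis and equality in law give
$$G(a,w)G(y,b)\to0,\qquad G'(a,w)G'(y,b)\to0.$$
By the last expression in (5), together with (9) and tightness,
$$G(x,b)\big(G'(a,w)-G(a,w)\big)\to0.$$
These three limits and tightness imply
$$G(x,b)\,G(a,w)\,\big(G'(y,b)-G(y,b)\big)\to0.$$
Multiplying by $d$ and applying (6), we obtain
$$(\omega-1)\,G(y,x)\,G(x,b)^2\,G(a,w)\to0.$$
Cancel $\omega-1$ by (8), and multiply by the tight quantity $G(a,w)/G(y,x)$. The result is $\big(G(a,w)G(x,b)\big)^2\to0$. ∎

**Proposition 1 (No counter-propagation).** *Under the hypotheses of Theorem 1, for almost every $(\lambda,\zeta)$, at least one of $R^+,R^-$ vanishes identically, and so does at least one of $L^+,L^-$.*

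*Proof.* A nonnegative form that vanishes on every $\delta_b$ is zero. So if the first claim fails, there are $a,b$ and $\eta>0$ such that
$$R^+(\delta_b)\ge\eta\quad\text{and}\quad R^-(\delta_a)\ge\eta$$
on an event of positive probability. Recall that $J_n$ has norm at most one and is supported on $2W$ sites. On this event, therefore, each of the sets
$$Y=\{y:|G(y,b)|^2\ge\eta/(2W)\},\qquad Y'=\{w:|G(a,w)|^2\ge\eta/(2W)\}$$
meets every interval of $2W$ sites that lies far enough to the right.

By Lemma 3, for all large $n$ the interval $[n,n+N)$ contains a $c'$-path whose endpoints $y,w$ satisfy $|G(a,w)G(y,b)|\ge\eta/(2W)$. The possible endpoint pairs form a deterministic set of size at most $N^2$. By Lemma 4, the maximum of $|G(a,w)G(y,b)|$ over this set tends to zero in probability, which is a contradiction. The argument on the left is identical. ∎

### 3.4 From currents to the index

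*Proof of Theorem 1.* Proposition 1 and (4) leave three possibilities at almost every $(\lambda,\zeta)$.

- If $R^+=L^+=0$ or $R^-=L^-=0$, then $\rho=0$.
- If $R^-=L^+=0$, then $\rho J_0\rho=\rho$.
- If $R^+=L^-=0$, then $\rho J_0\rho=-\rho$.

In every case, one of the finite-rank maps $\pm\rho J_0$ is an idempotent whose range is the span of the columns of $\rho$. Its trace is then $\operatorname{rank}\rho$, so Lemma 1(c) gives
$$\operatorname{rank}\rho(\zeta)=|\nu|.$$
By Fubini's theorem, almost surely this holds for almost every $\zeta$. The shift is multiplication by the variable on $L^2(\mathbb T,m)$, and the theorem follows. ∎

## 4 The singular spectrum

We first record how $G$ depends on a single phase. Fix $x$, and let $U^0$ be $U$ with $\lambda_x$ replaced by zero. Set
$$g=(1-zU^0)^{-1}\delta_x,\qquad \varphi=z\,(Sg)(x).$$
Neither depends on $\lambda_x$. The decomposition $g=\delta_x+zU^0g$ is orthogonal, and $(1-zU)g=(1-\lambda_x\varphi)\delta_x$. It follows that $g(x)=1$ and
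$$(1-|z|^2)\|g\|^2=1-|\varphi|^2,\qquad G\delta_x=\frac{g}{1-\lambda_x\varphi},\qquad \rho(x,x)=\frac{1-|\varphi|^2}{|1-\lambda_x\varphi|^2}. \tag{10}$$

### 4.1 Nonzero index

The protected channels are visible from some site at almost every $\zeta$. We show that they are visible from every site, which leaves no room for singular spectrum.

*Proof of Theorem 2.* Let $x,y$ be linked. By Lemma 1(b), at least one of $G(x,y)$ and $G(y,x)$ is nonzero almost everywhere. Let $\mathcal E$ be the set of $(\lambda,\zeta)$ at which all radial limits exist, one of these two entries is nonzero, and
$$\rho(x,x)>0,\qquad\rho(y,y)=0.$$

Take a point of $\mathcal E$ and multiply $\lambda_x$ by $\omega\neq1$. Exclude the at most one value of $\omega$ for which $d(\zeta)=0$, and put $\gamma=(\omega-1)/d$. Inside the disc, (6) reads
$$G'\delta_y=G\delta_y+\gamma\,G(x,y)\,G\delta_x,\qquad \delta_y^*G'=\delta_y^*G+\gamma\,G(y,x)\,(\delta_x^*G-\delta_x^*).$$
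Multiply by $(1-|z|^2)^{1/2}$, take norms, and let $z\to\zeta$. By (3),
$$\rho'(y,y)=|\gamma G(x,y)|^2\rho(x,x)=|\gamma G(y,x)|^2\rho(x,x)>0.$$
Hence, for fixed $(\lambda_{\neq x},\zeta)$, at most two values of $\lambda_x$ give a point of $\mathcal E$. The conditional law of $\lambda_x$ has no atoms, so $\mathcal E$ is null.

By Lemma 1(c), some diagonal entry of $\rho(\zeta)$ is positive for almost every $\zeta$. Connectedness now shows that almost surely all diagonal entries are positive almost everywhere.

Fix $x$ and condition on $\lambda_{\neq x}$. By (10), $\rho(x,x)=(1-|\varphi|^2)|G(x,x)|^2$. Therefore
$$Z=\{\zeta:|\varphi(r\zeta)|\to1\text{ as }r\uparrow1\}$$
is almost surely a null set, and it does not depend on $\lambda_x$.

Let $\mu_{\lambda_x}$ be the measure whose Poisson integral is $\rho(x,x)$. This is the spectral measure of $\delta_x$, up to complex conjugation of the variable. Its singular part is carried by the points where the Poisson integral tends to infinity, and by (10) these points lie in $Z$.

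Averaging the last expression in (10) over uniform $\lambda_x$ gives $1$. Thus $\int\mu_{\lambda_x}\,dm(\lambda_x)=m$, and $\mu_{\lambda_x}(Z)=0$ for $m$-almost every $\lambda_x$. The same then holds under the conditional law of $\lambda_x$. So almost surely every $\delta_x$ has an absolutely continuous spectral measure. ∎

*Proof of Corollary 1.* The first claim combines Theorems 1 and 2. If $\nu>0$, then Lemma 1(c) forces the second case in Section 3.4, so $L^+=0$. For finitely supported $\psi$, Parseval's identity gives
$$(1-r^2)\sum_{t\ge0}r^{2t}\|Q_n^\perp U^t\psi\|^2=\int(1-r^2)\|Q_n^\perp G(r\zeta)\psi\|^2\,dm(\zeta).$$
By the proof of Lemma 2, the integrand tends to $L^+(\psi)=0$ almost everywhere. It is bounded by $\langle\psi,\rho(r\zeta)\psi\rangle$, which converges in $L^1(m)$ by Theorem 2. Hence the Abel means tend to zero. The terms are nonnegative, so the Cesàro means also tend to zero. General $\psi$ follow by approximation. ∎

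### 4.2 Zero index

When $\nu=0$, Theorem 1 implies that a wave entering a half-line is eventually reflected in full. Compactness makes this uniform over all walks, so a slab of some fixed length transmits very little. Placing such slabs in series gives the following bound.

**Proposition 2 (Fractional moments).** *Under the hypotheses of Theorem 3, there are $C,\kappa_0>0$, depending only on $W,c,\ell$, such that*
$$\mathbb E|G(x,y)|^{1/2}\le Ce^{-\kappa_0|x-y|}\quad\text{for all }x,y\text{ and }|z|<1.$$

The proof is in Appendix B.

*Proof of Theorem 3.* Let $\mathbb E_x$ denote the average over $\lambda_x$. By (10) and $\|g\|\ge1$,
$$\mathbb E_x(1-|z|^2)|G(w,x)|^2=\frac{|g(w)|^2}{\|g\|^2}\le|g(w)|^{1/2}\le\mathbb E_x|G(w,x)|^{1/2}.$$
The last step is subharmonicity in $\lambda_x$. Now (3), the Cauchy–Schwarz inequality and Proposition 2 give
$$\mathbb E|\rho(z)(x,y)|\le C\sum_we^{-\kappa_0(|w-x|+|w-y|)/2}\le C'e^{-\kappa_0|x-y|/4}.$$
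Since $\rho(r\zeta)=\sum_{t\in\mathbb Z}r^{|t|}\zeta^tU^t$, we have
$$\sup_t|U^t(x,y)|\le\liminf_{r\uparrow1}\int|\rho(r\zeta)(x,y)|\,dm(\zeta).$$
Fatou's lemma gives the stated bound. The bound makes every orbit $\{U^t\delta_y\}$ almost surely precompact, so the spectrum is pure point. ∎

## 5 Examples

**Network models.** Consider a connected periodic directed network on a strip of finite width. Each node carries a unitary scattering matrix with no zero entries, and each link carries an independent uniform phase. The index is the number of links crossing a transversal cut to the right minus the number crossing to the left.

For the Chalker–Coddington model with an odd number of alternating chains, $|\nu|=1$. The model is therefore almost surely unitarily equivalent to a single shift, at every width and for all nondegenerate scattering parameters. With an even number of chains, $\nu=0$ and the model is dynamically localized.

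**Purity fails for discrete phases.** Let $V$ be the shift, and let $P$ be the orthogonal projection of $\mathbb C^2$ onto the span of $(1,1)$. The walk
$$S=V\otimes P+1\otimes(1-P)$$
on $\ell^2(\mathbb Z)\otimes\mathbb C^2$ is uniformly connected and has index $1$. Take i.i.d. two-valued phases. Theorem 1 applies, so the absolutely continuous part of $U$ is one shift. However, $\delta_n\otimes(1,-1)$ is an eigenvector whenever the two phases at $n$ agree, and this happens for infinitely many $n$.

## 6 Discussion

For uniformly connected one-dimensional walks, the index accounts for all of the absolutely continuous spectrum that survives random phases. For independent uniform phases it decides the spectral type completely.

At index zero with other phase distributions, we prove only that the spectrum is singular. Theorem 1 concerns almost every spectral parameter, and Appendix B uses rotation invariance to pass to a fixed one. We do not know whether condition (2) alone implies pure point spectrum. It would also be interesting to treat walks with a time reversal symmetry, where the index takes values in $\mathbb Z_2$.

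## A Section 3 proofs

*Proof of Lemma 1.* For a unit vector $f$, the analytic function $F(z)=\langle f,Gf\rangle$ has positive real part and $F(0)=1$. Hence $|F|^{1/2}\le\sqrt2\operatorname{Re}F^{1/2}$, and the mean of $|F|^{1/2}$ over any circle centered at zero is at most $\sqrt2$. By polarization, an off-diagonal entry of $G$ is a combination of four such functions with coefficients of modulus $1/2$. So every entry lies in the Hardy space $H^{1/2}$, has radial limits almost everywhere, and satisfies (a).

For $x\ne y$, the function $G(x,y)/z$ lies in $H^{1/2}$ and equals $U(x,y)$ at zero. Jensen's inequality gives (b).

For (c), write $J_0=U^{-1}[Q_0,U]$. For $k\geq1$, the finite-rank matrix $[Q_0,U^k]$ has zero diagonal. Expanding the commutator and using cyclicity of the trace,
$$0=\operatorname{tr}[Q_0,U^k]=k\operatorname{tr}\big(U^{k-1}[Q_0,U]\big)=k\operatorname{tr}(J_0U^k).$$
Thus $\operatorname{tr}(J_0G)=\operatorname{tr}(J_0G^*)=\nu$ in the disc, and $\operatorname{tr}(J_0\rho)=\nu$ by (3). Only finitely many entries are involved, so the identity passes to radial limits. ∎

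*Proof of Lemma 2.* Let $0<|z|<1$, and put $u=Gf$ and $v=G^*f$. Then
$$Uu=z^{-1}(u-f),\qquad Uv=\bar zv+Uf.$$
For $n>\max\operatorname{supp}f+W$, it follows that
$$\langle u,J_nu\rangle=(|z|^{-2}-1)\|Q_nu\|^2,\qquad \langle v,J_nv\rangle=-(1-|z|^2)\|Q_nv\|^2,\qquad\langle v,J_nu\rangle=0.$$
For $n<\min\operatorname{supp}f-W$, the same formulas hold with $Q_n^\perp$ in place of $Q_n$ and with the signs reversed.

Let $z\to\zeta$ radially. Any fixed finite set of coordinates contributes nothing to the right-hand sides in the limit. So the four forms are nonnegative and independent of $n$. By (3),
$$\langle f,\rho f\rangle=(1-|z|^2)\|u\|^2=(1-|z|^2)\|v\|^2,$$
which gives the first two equalities in (4).

At $\zeta$, put $h=\rho f=u+v-f$. For large $n$ the cross terms vanish, and $\langle h,J_nh\rangle=R^+(f)-R^-(f)$. The formulas for $Uu$ and $Uv$ give $Uh=\bar\zeta h$ coordinatewise. By (1), $\langle h,J_nh\rangle$ is therefore the same for all $n$. ∎

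*Proof of Lemma 3.* Choose an integer $K$ with $Kc^2>2W+1$. Put $N=2W(\ell+1)K$, and choose $0<c'\le c$ with $2WN(c')^2\le1$. Let $A\subseteq I$ be the set of sites reachable from $Y$ by $c'$-paths inside $I$. Suppose that $A\cap Y'=\emptyset$.

Split $I$ into $K$ blocks of $2W(\ell+1)$ sites. The middle $2W$ sites of each block meet both $A$ and $I\setminus A$. So they contain two consecutive sites of which exactly one is in $A$. A chain of at most $\ell$ $c$-links joins these two sites and stays inside the block. Hence the block contains a $c$-link between $A$ and $I\setminus A$. By the definition of $A$, its large entry must point into $A$. Thus
$$\sum_{x\in A,\,y\notin A}|S(x,y)|^2\ge Kc^2.$$

The matrix $(|S(x,y)|^2)$ is doubly stochastic and $A$ is finite, so this inflow equals the outflow from $A$. At most $2W$ of the outflow leaves $I$. At most $2WN(c')^2\le1$ of it goes to $I\setminus A$. This contradicts the choice of $K$. ∎

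## B Proof of Proposition 2

Throughout this appendix, the phases are independent and uniform. For $\Lambda\subseteq\mathbb Z$, let $U_\Lambda=1_\Lambda U1_\Lambda$. Let $G_\Lambda$ be $(1-zU_\Lambda)^{-1}$ on $\ell^2(\Lambda)$, extended by zero. We abbreviate $G_a=G_{[a,\infty)}$.

**Lemma 5.** *For finite $B\subseteq\Lambda$ and $|z|<1$, the expectation of $\|1_BG_\Lambda1_B\|^{1/2}$ given the phases outside $B$ is at most $4|B|^2$.*

*Proof.* Multiply all phases in $B$ by a common $\omega$ with $|\omega|\le1$. For a unit vector $f$ supported in $B$, the function $\omega\mapsto\langle f,G_\Lambda f\rangle$ is analytic and has positive real part. It equals $1$ at $\omega=0$, because the rows of $U$ in $B$ then vanish. As in Lemma 1(a), the mean of $|G_\Lambda(x,y)|^{1/2}$ over $\omega\in\mathbb T$ is at most $4$ for $x,y\in B$. These rotations preserve the law of the phases, and summing over the entries finishes the proof. ∎

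Let $\mathcal S$ be the set of walks of index zero with bandwidth $W$ and connectivity constants $c,\ell$. It is compact under entrywise convergence. It is also invariant under translations and reflections of $\mathbb Z$.

**Lemma 6.** *The quantity*
$$e_T(S)=\mathbb E\,\big\|U_{[0,\infty)}^T\,Q_0UQ_0^\perp\big\|_{\mathrm{HS}}^2$$
*tends to zero as $T\to\infty$, uniformly over $S\in\mathcal S$.*

*Proof.* Each $e_T$ is continuous on $\mathcal S$, and the sequence is nonincreasing. By Dini's theorem, pointwise convergence suffices. Only the columns $b\in[-W,0)$ of $Q_0UQ_0^\perp$ are nonzero. Fix such a $b$, and put
$$f=Q_0U\delta_b,\qquad u=G_0f,\qquad o=Q_0^\perp U(\delta_b+zu).$$
Then $U(\delta_b+zu)=u+o$. Taking norms gives
$$(1-|z|^2)\|u\|^2+\|o\|^2=1.$$
The vector
$$h=(1-zU)u=f-zQ_0^\perp Uu=U\delta_b-o$$
is supported in $[-W,W)$ and has norm at most $2$. Since $u=Gh$, (3) gives
$$(1-|z|^2)\|u\|^2=\langle h,\rho(z)h\rangle\le4\sum_{x\in[-W,W)}\rho(z)(x,x).$$
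By Theorem 1, almost surely the right side has radial limit zero almost everywhere. The left side is at most $1$. Dominated convergence and Parseval's identity yield
$$(1-r^2)\sum_{t\ge0}r^{2t}\|U_{[0,\infty)}^tf\|^2\to0\quad\text{as }r\uparrow1.$$
The norms are nonincreasing in $t$, so they tend to zero. They are at most one, so their squares also tend to zero in expectation. ∎

*Proof of Proposition 2.* Fix $T$, to be chosen below, and let $L=(T+1)W$.

**One slab.** For $A=[a,a+L)$, define the transmission matrix
$$\tau_A=Q_{a+L}UG_AUQ_a^\perp.$$
Multiplying all phases by $\zeta\in\mathbb T$ turns $\tau_A(z)$ into $\zeta^2\tau_A(\zeta z)$. By rotation invariance and Parseval's identity,
$$\mathbb E\|\tau_A\|_{\mathrm{HS}}^2\le\mathbb E\sum_{b<a}\sum_{t\ge0}\|Q_{a+L}UU_A^tf_b\|^2,\qquad f_b=Q_aU\delta_b.$$
By the bandwidth, the terms with $t<T$ vanish and $U_A^Tf_b=U_{[a,\infty)}^Tf_b$. Each remaining term is at most $\|U_A^tf_b\|^2-\|U_A^{t+1}f_b\|^2$. The sum telescopes, and so
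$$\mathbb E\|\tau_A\|^2_{\mathrm{HS}}\le\sup_{\mathcal S}e_T.$$
By Lemma 6 and Jensen's inequality, we can fix $T$ such that
$$4W^2\,\mathbb E\|\tau_A\|^{1/2}\le\tfrac12\quad\text{for all }a\text{ and }z. \tag{11}$$

**Slabs in series.** Fix a site $x$, and for $a\le x$ put
$$M(a)=\mathbb E\|\delta_x^*G_aUQ_a^\perp\|^{1/2}.$$
Lemma 5, applied to the set $\{x\}\cup[a,a+W)$, gives $M(a)\le4(W+1)^2$.

Let $a'=a+L+W$ and $B=[a+L,a')$, and suppose that $x\ge a'$. The resolvent identity gives
$$\delta_x^*G_a1_A=z\,\delta_x^*G_a1_BUG_A,\qquad \delta_x^*G_a1_B=z\,\delta_x^*G_{a'}U1_BG_a1_B.$$
Combining the two,
$$\delta_x^*G_aUQ_a^\perp=z^2\,\big(\delta_x^*G_{a'}UQ_{a'}^\perp\big)\,\big(1_BG_a1_B\big)\,\tau_A.$$
The first factor depends only on the phases in $[a',\infty)$. The norm of $\tau_A$ depends only on the phases in $A$. Average the middle factor over the phases in $B$ by Lemma 5, and then use independence and (11). This gives
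$$M(a)\le\tfrac12M(a').$$
Iterating, $M(a)\le Ce^{-\kappa_0(x-a)}$.

**Conclusion.** Let $y<x$, and put $a=y+1$ and $B_0=[a-W,a)$. The resolvent identity gives
$$G(x,y)=z\,\big(\delta_x^*G_aUQ_a^\perp\big)\,1_{B_0}G\delta_y.$$
Averaging first over the phases in $B_0$, we obtain $\mathbb E|G(x,y)|^{1/2}\le4W^2M(y+1)$. The case $y>x$ follows by reflection, and the case $y=x$ is covered by Lemma 5. ∎
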